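\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title{Realizing H\"older Potentials as Jacobians of Expanding Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

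\begin{abstract}
We prove that every H\"older potential over an expanding map of a closed
manifold is, up to a constant and a coboundary, the geometric potential of a
topologically conjugate $C^{1+\beta}$ expanding map. Thus every H\"older
equilibrium state is the invariant volume of a differentiable model. In
dimension two and higher, we show that each potential has infinitely many
realizations, no two of which are $C^1$ conjugate.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

Let $M$ be a closed connected manifold. A $C^1$ map $f\colon M\to M$ is
\emph{expanding} if, for some Riemannian metric and some $\sigma>1$,
\[\|Df\,v\|\geq\sigma\|v\|\qquad\text{for all }v\in TM.\]
When $Df$ is H\"older continuous, $f$ has a unique absolutely continuous
invariant probability, which is the equilibrium state of the \emph{geometric
potential} $-\log|\det Df|$. Conjugacies between expanding maps are
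bi-H\"older. Hence each such map in a topological conjugacy class determines a
H\"older potential of zero pressure over any fixed member of the class. The
\emph{realization problem} asks which potentials, up to cohomology, arise in
this way.

On the circle they all do, because the distribution function of the equilibrium
state can be used as a new coordinate; see Cui, Jiang and Quas \cite{CJQ99} and
Jiang \cite{J08}. In 1993, Cawley \cite{C93} solved the corresponding problem for
Anosov diffeomorphisms of $\TT^2$. Related realization theorems are due to Pinto
and Rand \cite{PR06} for hyperbolic sets on surfaces and to Asaoka \cite{A08} for
codimension-one Anosov flows. Kucherenko and Quas \cite{KQ24} used realization to
describe the geometric pressure functions of area-preserving Anosov maps of
$\TT^2$. In all of these works, a measure is turned into a coordinate on a
one-dimensional object. For expanding maps in higher dimensions, Hu, Jiang and
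Jiang \cite{HJJ17} showed that the entropy of the invariant volume can be made
arbitrarily small, and Gogolev and Rodriguez Hertz \cite{GRH23} showed that the
Jacobian usually determines a $C^2$ map up to smooth conjugacy. To our knowledge,
the realization problem has not been solved for any expanding map in dimension
two or more, including $x\mapsto2x$ on $\TT^2$. Here we solve it for all
expanding maps.

Every expanding map is conjugate to an expanding endomorphism $L$ of an
infra-nilmanifold (see Theorem \ref{thm:gromov}), so we state the result for
$L$. Write $\vol$ for the normalized Haar volume and $P(\varphi)$ for the
topological pressure. For each H\"older potential $\varphi$, the function
$\varphi-P(\varphi)$ is cohomologous to $\log g$, where $g$ is positive and
H\"older and
\begin{equation}\label{eqn:g}
  \sum_{y\in L^{-1}x}g(y)=1\qquad\text{for all }x.
\end{equation}
We call $g$ the \emph{normalization} of $\varphi$.

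\begin{mainthm}\label{thm:A}
Let $L$ be an expanding endomorphism of an infra-nilmanifold $M$, and let
$\varphi\colon M\to\RR$ be a H\"older potential with normalization $g$. There are
$\beta>0$, a $C^{1+\beta}$ expanding map $f\colon M\to M$ preserving $\vol$, and a
bi-H\"older homeomorphism $h$ homotopic to the identity, such that
$h\circ f=L\circ h$ and the following hold.
\begin{enumerate}
  \item $|\det Df|=1/(g\circ h)$. In particular, the geometric potential of $f$
  is cohomologous to $\varphi\circ h-P(\varphi)$.
  \item $h_*\vol$ is the equilibrium state of $\varphi$.
  \item $f$ is joined to $L$ by a $C^1$-continuous path of expanding maps.
\end{enumerate}
\end{mainthm}

There is no smallness assumption on $\varphi$, and $L$ need not be conformal or
diagonalizable. The exponent $\beta$ depends on $L$ and $\varphi$, and $f$ is
differentiable for the standard smooth structure of $M$. We call such an $f$ a
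\emph{realization} of $\varphi$. On the circle, realizations are unique up to
smooth conjugacy. In higher dimensions they never are.

\begin{mainthm}\label{thm:B}
If $\dim M\geq2$, then every H\"older potential has infinitely many realizations,
no two of which are $C^1$ conjugate.
\end{mainthm}

Suppose that $L$ is a toral endomorphism with irreducible characteristic
polynomial and that $g$ is not constant. By \cite[Section 2]{GRH23}, any two $C^2$
realizations are then $C^1$ conjugate. Theorem \ref{thm:B} shows that this
rigidity fails for maps whose derivative is only assumed to be H\"older.

\begin{maincor}\label{cor:C}
Let $f_0$ be an expanding map of a closed connected manifold. Let $f$ range over
the expanding maps with H\"older derivative that are topologically conjugate to
$f_0$, and $h$ over the conjugacies from $f$ to $f_0$.
\begin{enumerate}
  \item The images under $h$ of the absolutely continuous invariant probabilities
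  of the maps $f$ are exactly the equilibrium states of H\"older potentials over
  $f_0$.
  \item The functions $t\mapsto P(f,-t\log|\det Df|)$ are exactly the functions
  $t\mapsto P(f_0,t\varphi)$ with $\varphi$ H\"older and $P(f_0,\varphi)=0$.
  \item For every continuous $\varphi$ and every $\delta>0$, there is such a pair
  $(f,h)$, with $f$ of class $C^\infty$, for which
  \[\Big|\int\big(\log|\det Df|+\varphi\circ h\big)\,d\nu-P(f_0,\varphi)\Big|<\delta\]
  for all $f$-invariant probabilities $\nu$.
\end{enumerate}
\end{maincor}

In Section \ref{sec:setting}, we present $L$ as a tower of skew products with
torus fibers and rescale the fibers to make the geometry nearly Euclidean. The
remaining sections treat the two difficulties of the problem. First, a potential
prescribes only the product of the singular values of $Df$, whereas $f$ must
expand every direction. In Section \ref{sec:approx}, we prove a doubling estimate
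for conformal measures, one fiber at a time. We use it to show that a version of
the heat flow map of Kim and Milman \cite{KM12} gives an expanding map with nearly
the right Jacobian. Second, the equation in Theorem \ref{thm:A}(1) involves $h$,
which depends on $f$ and is only H\"older. In Section \ref{sec:exact}, we solve
this equation by a fixed point argument in which the potential supplied to
Section \ref{sec:approx} is itself an unknown. We then deduce Theorem \ref{thm:B}
and Corollary \ref{cor:C}.

\section{Expanding Maps of Infra-nilmanifolds}\label{sec:setting}

\subsection{Algebraic Models}

Let $N$ be a simply connected nilpotent Lie group. We identify $N$ with its Lie
algebra by the exponential map. Then the identity is $0$, the product $xy$ is
polynomial, automorphisms are linear, and Lebesgue measure $dx$ is a Haar measure.
Let $H\subset\Aut(N)$ be a finite group. Let $\Gamma\subset N\rtimes H$ be a
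discrete, cocompact, torsion-free subgroup projecting onto $H$, acting on $N$ by
$(a,Q)x=a\,Q(x)$. The quotient $M=\Gamma\backslash N$ is an
\emph{infra-nilmanifold}.

Suppose that $L\in\Aut(N)$ has all its eigenvalues outside the closed unit disk
and that $L\Gamma L^{-1}\subset\Gamma$. Then $LHL^{-1}=H$, and $L$ induces a map of
$M$, called an \emph{expanding endomorphism} and also denoted by $L$.

\begin{theorem}[Shub, Franks, Gromov]\label{thm:gromov}
Every expanding map of a closed connected manifold is topologically conjugate to
an expanding endomorphism of an infra-nilmanifold.
\end{theorem}

\begin{proof}
See \cite{S69,F70,G81}, and \cite{D12} for the precise formulation. An affine model
takes the form above once its fixed point in $N$ is translated to $0$.
\end{proof}

We identify functions, vector fields and measures on $M$ with their
$\Gamma$-invariant lifts to $N$. Tangent vectors to $N$ are written in the
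left-invariant frame, in which the derivative of $L$ is $L$ itself. An
$H$-invariant inner product on the Lie algebra defines a left-invariant Riemannian
metric, for which $N\rtimes H$ acts by isometries.

\subsection{Transfer Operators and Conformal Measures}

For $\psi\in C(M)$, let
\[\LL_\psi\xi(x)=\sum_{y\in L^{-1}x}e^{\psi(y)}\xi(y),\qquad \xi\in C(M).\]

\begin{theorem}[Ruelle--Perron--Frobenius]\label{thm:rpf}
Let $\psi$ be H\"older. There is a unique probability $\mu_\psi$ with
$\LL_\psi^*\mu_\psi=e^{P(\psi)}\mu_\psi$, and there is a positive H\"older function
$u$ with $\LL_\psi u=e^{P(\psi)}u$. The potential $\psi$ has a unique equilibrium
state, which is proportional to $u\mu_\psi$.
\end{theorem}

\begin{proof}
See Walters \cite{W78}.
\end{proof}

The normalization of $\psi$ is $e^{\psi-P(\psi)}u/(u\circ L)$. We call $\mu_\psi$
the \emph{conformal measure} of $\psi$. By uniqueness and the continuity of
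pressure, $\mu_\psi$ depends weak$^*$ continuously on the H\"older potential
$\psi$ in the uniform norm. Its lift to $N$ satisfies
\begin{equation}\label{eqn:conf}
  d(L^p_*\mu_\psi)(y)=\exp\Big(\sum_{i=1}^p\psi(L^{-i}y)-pP(\psi)\Big)\,d\mu_\psi(y),
  \qquad p\geq1.
\end{equation}

\subsection{A Tower of Skew Products}

The lattice $\Gamma\cap N$ meets each term of the lower central series of $N$ in a
lattice, and it induces a lattice in each successive quotient
\cite[Chapter II]{R72}. Both $L$ and $H$ map these quotient lattices into
themselves. For $H$, this holds because inner automorphisms act trivially on the
quotients. Refining the series by invariant rational subspaces, we obtain ideals
\[N=N_1\supset N_2\supset\dots\supset N_{k+1}=\{0\},\]
invariant under $L$ and $H$, with these properties:
\begin{itemize}
  \item $[N,N_j]\subset N_{j+1}$;
  \item $\Lambda_j:=\Gamma\cap N_j$ is cocompact in $N_j$;
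  \item $N_j/N_{j+1}$ has no proper nonzero rational subspace invariant under both
  $L$ and $H$.
\end{itemize}
Thus $L$ acts on $\Lambda_1\backslash N$ as an iterated skew product with torus
fibers. Choose an $H$-invariant complement $E_j$ of $N_{j+1}$ in $N_j$, and write
$z_j$ for the $E_j$-component of $z\in N$. Let $L_j$ be the map induced by $L$ on
$E_j\cong N_j/N_{j+1}$.

\begin{example}
For $L=\left(\begin{smallmatrix}3&1\\1&2\end{smallmatrix}\right)$ on $\TT^2$ we have
$k=1$, and all the terms $o(1)$ below vanish. For
$L=\left(\begin{smallmatrix}2&0\\1&2\end{smallmatrix}\right)$ we have $k=2$. For the
dilation $(x,y,z)\mapsto(2x,2y,4z)$ of a Heisenberg nilmanifold we have $k=3$. The
tower is needed to handle Jordan blocks and brackets such as these.
\end{example}

\begin{lemma}\label{lem:linear}
There is an $H$-invariant inner product on $E_j$ for which $L_j=U_je^{A_j}$, where
$U_j$ is orthogonal and $A_j$ is symmetric, positive definite, and commutes with
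$U_j$ and $H$.
\end{lemma}

\begin{proof}
Write $L_j=U_je^{A_j}Z$ as the product of its commuting elliptic, hyperbolic and
unipotent parts. Some power $L^q$ commutes with the finite group $H$. So $H$
commutes with $e^{qA_j}$ and $Z^q$, and hence with $A_j$ and $Z$. The matrix $Z$ is
rational, so $\ker(Z-I)$ is a nonzero rational subspace invariant under $L_j$ and
$H$. Therefore $Z=I$.

Now $U_j$ normalizes the action of $H$, so together they generate a relatively
compact group. This group preserves each eigenspace of $A_j$. Choose an invariant
inner product for which these eigenspaces are orthogonal. The eigenvalues of $A_j$
are positive because $L$ is expanding.
\end{proof}

Put $U=\bigoplus U_j$ and $A=\bigoplus A_j$, and let $0<a_-\leq a_+$ be the extreme
eigenvalues of $A$. Let $|\cdot|_0$ be the norm of the orthogonal sum
$\bigoplus E_j$, and let $d_0$ be the associated Riemannian distance. There are $C$
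and $\theta\in(0,1)$ with $|L^{-i}v|_0\leq C\theta^i|v|_0$ for all $i\geq0$. The next
lemma says that the fibers of the tower have bounded diameter.

\begin{lemma}\label{lem:fiber}
There is $c_0>0$ such that, for all $j$, $y\in N$ and $v\in N_j$, one can find
$\gamma\in\Lambda_j$ and $w\in N_j$ with $\gamma y=yvw$ and $|w|_0\leq c_0$.
\end{lemma}

\begin{proof}
Choose compact sets $Y_j$ with $N_j=\Lambda_jY_j$. As $\Lambda_j$ is normal in
$\Lambda_1$, we have $y^{-1}\Lambda_jy=y_0^{-1}\Lambda_jy_0$ for some $y_0\in Y_1$.
Hence $N_j=(y^{-1}\Lambda_jy)(y_0^{-1}Y_jy_0)$. Write $v=(y^{-1}\gamma y)w^{-1}$
accordingly.
\end{proof}

\subsection{Nearly Euclidean Metrics}

For an integer $m\geq2$, put $m_j=m^{k-j}$ and define a new Euclidean norm by
\[|v|^2=\sum_{j=1}^k|e^{m_jA_j}v_j|_0^2=\sum_{j=1}^k|L_j^{m_j}v_j|_0^2 .\]
We write $\langle\cdot,\cdot\rangle$, $d$ and $B(x,R)$ for its inner product,
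Riemannian distance and Riemannian balls. In this norm $U$ and $H$ are still
orthogonal and $A$ is still symmetric. Note that $d(x,xz)\leq|z|$.

\begin{lemma}\label{lem:flat}
As $m\to\infty$, we have $|(L-Ue^A)w|\leq o(1)|w|$ and $|[v,w]|\leq o(1)|v||w|$,
uniformly in $v$ and $w$.
\end{lemma}

\begin{proof}
Let $w\in E_j$. Both $(L-Ue^A)w$ and $[v,w]$ lie in $N_{j+1}$, so they vanish if
$j=k$. For $j<k$, we have $|\cdot|\leq e^{a_+m_{j+1}}|\cdot|_0$ on $N_{j+1}$, while
$|w|_0\leq e^{-a_-m_j}|w|$ and $|v|_0\leq|v|$. Finally,
$a_+m_{j+1}-a_-m_j\to-\infty$.
\end{proof}

Consequently, in orthonormal coordinates the coefficients of the polynomial $xy$
tend to those of $x+y$. The Riemannian metric tends smoothly to the Euclidean one
on bounded sets, and its curvature is bounded uniformly in $m$. For large $m$, the
map $L^{-1}$ contracts $d$.

\section{An Approximate Realization}\label{sec:approx}

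In this section, constants denoted by $C$ and $c$ are positive and do not depend
on $m$. The notation $o(1)$ refers to the limit $m\to\infty$.

\subsection{Doubling Along Fibers}

For $b>0$, let $\BB(b)$ be the set of H\"older potentials $\psi$ on $M$ such that
\begin{equation}\label{eqn:bowen}
  \Big|\sum_{i=1}^p\big(\psi(L^{-i}x)-\psi(L^{-i}y)\big)\Big|\leq b\,(1+d_0(x,y))
  \qquad\text{for all }x,y\in N,\ p\geq1.
\end{equation}
Every H\"older potential belongs to some $\BB(b)$. Put $R_0=kc_0+1$. A nonzero
Radon measure $\mu$ on $N$ is called \emph{$K$-regular} if
\[\mu(B(x,2R_0))\leq K\mu(B(x,R_0))\qquad\text{for all }x\in N.\]
Denker and Gordin \cite{DG99} showed that Gibbs measures of fibered systems have a
Gibbs property along the fibers. The following estimate is of that kind, and we
prove it directly. What matters is that $K$ does not depend on $m$, although the
balls become very eccentric as $m$ grows.

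\begin{proposition}\label{prop:doubling}
For every $b$ there is $K$ such that, for all sufficiently large $m$, all $n\geq0$
and all $\psi\in\BB(b)$, the measure $\mu=L^n_*\mu_\psi$ is $K$-regular.
\end{proposition}

\begin{proof}
Fix $x\in N$. We define maps $T_j$ on $\{xz\colon|z|\leq4R_0\}$ that make the $j$th
component of $z$ small. Given $z$, set
\[y=L^{m_j}(xz),\qquad v=-L_j^{m_j}z_j\in E_j .\]
Then $|v|_0=|z_j|\leq4R_0$. Take $\gamma$ and $w$ from Lemma \ref{lem:fiber}, choosing
the first possible $\gamma$ in a fixed enumeration of $\Lambda_j$. Put
\[T_j(xz)=L^{-m_j}(\gamma y)=xzu,\qquad\text{where }u=L^{-m_j}(vw)\in N_j .\]
We have $u_j=-z_j+L_j^{-m_j}w_j$, so $|z_j+u_j|=|w_j|_0\leq c_0$. For $l>j$,
\[|u_l|\leq e^{a_+m_l}\,C\theta^{m_j}|vw|_0=o(1).\]
By Lemma \ref{lem:flat}, $zu=z+u+o(1)$. So $T_j$ replaces $z_j$ by a vector of length
at most $c_0+o(1)$, and it changes the other components by $o(1)$.

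For large $m$, each point of $B(x,2R_0)$ has the form $xz$ with $|z|\leq3R_0$. When
we apply $T_1,\dots,T_k$ in turn, the norm stays below $3R_0+kc_0+o(1)<4R_0$, and it
ends below $kc_0+o(1)<R_0$. Thus $T_k\circ\dots\circ T_1$ maps $B(x,2R_0)$ into
$B(x,R_0)$.

It remains to compare masses. In the coordinate $y$, the map $T_j$ is given on
countably many Borel pieces by elements of $\Lambda_1$, and these preserve
$\mu_\psi$. It moves points by $d_0$-distance at most $|v|_0+|w|_0\leq5R_0$. Hence it
is at most $q$-to-one, where
\[q=\sup_{y\in N}\#\{\gamma\in\Lambda_1\colon d_0(\gamma y,y)\leq5R_0\}<\infty.\]
In the same coordinate, $\mu$ becomes $L^{n+m_j}_*\mu_\psi$. By \eqref{eqn:conf} and
\eqref{eqn:bowen}, the values of its density at $y$ and $\gamma y$ differ by a factor
of at most $e^{b(1+5R_0)}$. Therefore $\mu(Y)\leq qe^{b(1+5R_0)}\mu(T_jY)$ for every
Borel set $Y$ in the domain of $T_j$. We may take $K=(qe^{b(1+5R_0)})^k$.
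\end{proof}

For the rest of the section, $K$ is fixed, constants may depend on it, and all
estimates are uniform over $K$-regular measures $\mu$. Let $\mu^x$ be the image of
$\mu/\mu(B(x,R_0))$ under left translation by $x^{-1}$.

\begin{lemma}\label{lem:growth}
For all $x,z\in N$ and $R>0$,
\[\mu^x(B(z,R_0))\geq K^{-1-|z|}\qquad\text{and}\qquad\mu^x(B(0,R))\leq e^{C(1+R)}.\]
\end{lemma}

\begin{proof}
If $d(y,z)\leq R_0$, then $B(y,R_0)\subset B(z,2R_0)$. Chaining along a geodesic, we
see that $\mu^x(B(z,R_0))$ lies between $K^{-1-d(0,z)}$ and $K^{1+d(0,z)}$. This gives
the first bound. By Fubini's theorem,
\[\mu^x(B(0,R))\int_{B(0,R_0)}dz\leq\int_{B(0,R+R_0)}\mu^x(B(z,R_0))\,dz .\]
The second bound follows from the Bishop--Gromov volume comparison.
\end{proof}

\subsection{Gaussian Transport}

Let $L=\hat Ue^{\hat A}$ be the polar decomposition of $L$ for the norm $|\cdot|$.
By Lemma \ref{lem:flat}, $\hat A=A+o(1)$, so $\hat A$ is positive definite for large
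$m$. It commutes with $H$, since the quadratic form $|Lv|^2$ is $H$-invariant. For
$0\leq t\leq1$, define
\[\kappa_t(\xi)=\det(e^{t\hat A})\exp\big(-\tfrac12|e^{t\hat A}\xi|^2\big).\]
For each $y\in N$, the flow $y\xi\mapsto y(e^{-t\hat A}\xi)$ carries the measure
$\kappa_0(y^{-1}x)\,dx$ to $\kappa_t(y^{-1}x)\,dx$. Let $w_y$ be the vector field that
generates this flow. Put
\begin{equation}\label{eqn:rhoX}
  \rho_t(x)=\int\kappa_t(y^{-1}x)\,d\mu(y),\qquad
  X_t(x)=\frac1{\rho_t(x)}\int\kappa_t(y^{-1}x)\,w_y(x)\,d\mu(y).
\end{equation}
These formulas commute with the action of $N\rtimes H$, and $X_t$ is unchanged when
$\mu$ is multiplied by a constant. So, in the chart $z\mapsto xz$, they are computed
from $\mu^x$.

The flow of $X_t$ is an anisotropic version of the heat flow map of \cite{KM12}.
Expressing the derivative of its velocity field as a covariance, as we do next, is
standard in that setting; see Mikulincer and Shenfeld \cite{MS23}.

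\begin{lemma}\label{lem:gauss}
Let $m$ be large. In the chart $z\mapsto xz$, $|z|\leq1$, the following hold
uniformly in $x$ and $t$.
\begin{enumerate}
  \item For each $s$, the $C^s$ norms of $X_t$ and $\nabla\log\rho_t$ are bounded.
  \item $DX_t(0)=-A+A\Sigma e^{2tA}+o(1)$, where $\Sigma=\Sigma(x,t)$ is symmetric
  and $\Sigma\geq cI$.
\end{enumerate}
\end{lemma}

\begin{proof}
The vectors $\xi=y^{-1}z$ and $w_y(z)$ are polynomials of bounded degree in $(y,z)$.
Their coefficients are within $o(1)$ of those of $z-y$ and $A(y-z)$. Since
$y=z\xi^{-1}$, we also have $|y|\leq C(1+|\xi|)^C$. Hence each $z$-derivative of the
integrands in \eqref{eqn:rhoX} is at most
\[C(1+|\xi|)^Ce^{-|\xi|^2/2}\leq Ce^{-d(y,z)^2/4}\leq Ce^{-d(0,y)^2/8},\]
with $C$ depending on the order of the derivative. By Lemma \ref{lem:growth}, the
last function has uniformly bounded integral and uniformly small tails with respect
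to the measures $\mu^x$. The ball $B(0,R_0)$ contributes at least $c$ to the
denominator of $X_t$. This proves (1).

The same bound holds when $y^{-1}z$, $w_y(z)$ and $\hat A$ are replaced by $z-y$,
$A(y-z)$ and $A$. On bounded sets of $y$, this replacement changes the integrands by
$o(1)$ in $C^1$. So $X_t$ is within $o(1)$, in $C^1$, of the field
\[z\mapsto A\Big(\int y\,d\pi_z(y)-z\Big),\]
where $\pi_z$ is the probability proportional to
$\exp(-\frac12|e^{tA}(z-y)|^2)\,d\mu^x(y)$. Differentiating at $z=0$ gives the formula
in (2), with $\Sigma=\Cov(\pi_0)$.

Let $\nu$ be a unit vector. By Lemma \ref{lem:growth}, each of the two balls
$B(\pm3R_0\nu,R_0)$ has $\pi_0$-mass at least $c$. For large $m$ we have
$\langle y,\nu\rangle\geq1$ on one of them and $\langle y,\nu\rangle\leq-1$ on the
other. Hence $\langle\Sigma\nu,\nu\rangle\geq c$.
\end{proof}

Let $\Psi$ be the flow of $X_t$ from time $0$ to time $1$. Define
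\[F=L\circ\Psi,\qquad\rho=\rho_0,\qquad\omega=\rho\,dx .\]
By Lemma \ref{lem:gauss}(1), $F$ is a smooth diffeomorphism of $N$ with
\begin{equation}\label{eqn:Fbounds}
  \sup_xd(Fx,Lx)\leq C,\qquad\Lip(F)\leq C.
\end{equation}
The map $\Psi$ commutes with every element of $N\rtimes H$ that preserves $\mu$. The
uniform tail bound in the proof of Lemma \ref{lem:gauss} also gives the following
continuity property.
\begin{itemize}
  \item[($*$)] If a sequence of $K$-regular measures converges vaguely to a nonzero
  measure, then the corresponding $\rho$ and $F$ converge in
  $C^\infty_{\mathrm{loc}}$ to those defined by the limit measure.
\end{itemize}

\subsection{Expansion of $F$}

We measure expansion in the norm
\[\|v\|_A^2=\langle A^{-1}v,v\rangle,\]
which is invariant under $U$ and $H$. The product $A\Sigma$ need not have a positive
symmetric part, and the factor $A^{-1}$ is chosen to cancel $A$.

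\begin{proposition}\label{prop:expand}
There is $\sigma>1$ such that, for all sufficiently large $m$ and every $K$-regular
measure, $\|DF\,v\|_A\geq\sigma\|v\|_A$ for all tangent vectors $v$. The same holds for
the maps $F_s$ obtained by using $sX_t$ in place of $X_t$, where $0\leq s\leq1$.
\end{proposition}

\begin{proof}
Let $v(t)$ be a tangent vector carried by the flow of $sX_t$ along a trajectory
$x(t)$, written in the left-invariant frame. In the chart centered at $x(t)$,
\[\dot v=s\,DX_t(0)v-\tfrac s2[X_t(0),v].\]
The bracket, which comes from the frame, has norm $o(1)|v|$ by Lemma \ref{lem:flat}.
Put $u(t)=e^{tA}v(t)$. Lemma \ref{lem:gauss}(2) gives
\[\dot u=\big(A\Sigma'+o(1)\big)u,\qquad
  \Sigma'=(1-s)I+s\,e^{tA}\Sigma e^{tA}\geq cI .\]
Since $c$ does not depend on $m$, for large $m$ we obtain
\[\frac d{dt}\|u\|_A^2=2\langle\Sigma'u,u\rangle+o(1)|u|^2\geq c|u|^2\geq ca_-\|u\|_A^2 .\]
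So $\|u(1)\|_A\geq e^{ca_-/2}\|v(0)\|_A$. Finally,
$DF_s\,v(0)=Lv(1)=(U+o(1))u(1)$, and $U$ preserves $\|\cdot\|_A$. We may take
$\sigma=e^{ca_-/4}$.
\end{proof}

\subsection{The Jacobian of $F$}

For a $C^1$ map $G$, write $J_\omega G=|\det DG|\,(\rho\circ G)/\rho$ for its Jacobian
with respect to $\omega$.

\begin{proposition}\label{prop:jac}
Let $m$ be large. Suppose that $\mu$ is $K$-regular and that
$L_*\mu=e^{\psi\circ L^{-1}-P}\mu$, where $P\in\RR$ and
$|\psi(x)-\psi(y)|\leq2\eps(1+d(x,y))$ for all $x,y\in N$. If $\eps$ is small enough,
then
\begin{equation}\label{eqn:JF}
  \log J_\omega F=P-\hat\psi\circ F,
\end{equation}
where $\hat\psi$ is a smooth function with
$|\hat\psi-\psi\circ L^{-1}|\leq C\eps$ and $\Lip(\hat\psi)\leq C\eps$.
\end{proposition}

\begin{proof}
For each $y$, the density $\kappa_t(y^{-1}x)$ solves the continuity equation for the
field $w_y$. Integrating in $y$ gives $\partial_t\rho_t+\dv(\rho_tX_t)=0$, so
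$\Psi_*\omega=\rho_1\,dx$. Since $\kappa_1(\xi)=|\det L|\,\kappa_0(L\xi)$, the measure
$F_*\omega$ has density $\int\kappa_0(y^{-1}x)\,d(L_*\mu)(y)$. That is,
$F_*\omega=e^{\hat\psi-P}\omega$, where
\begin{equation}\label{eqn:psihat}
  e^{\hat\psi(x)}=\frac1{\rho(x)}\int\kappa_0(y^{-1}x)\,e^{\psi(L^{-1}y)}\,d\mu(y).
\end{equation}
This proves \eqref{eqn:JF}.

Fix $x_0$ and put $\Delta(y)=e^{\psi(L^{-1}y)-\psi(L^{-1}x_0)}-1$. As $L^{-1}$ contracts
$d$, we have $|\Delta(y)|\leq C\eps e^{Cd(x_0,y)}$. Now
\[e^{\hat\psi(x)-\psi(L^{-1}x_0)}
  =1+\frac1{\rho(x)}\int\kappa_0(y^{-1}x)\,\Delta(y)\,d\mu(y).\]
By the bounds in the proof of Lemma \ref{lem:gauss}, the last term and its derivative
at $x=x_0$ are at most $C\eps$. Taking logarithms finishes the proof.
\end{proof}

\section{Exact Realization}\label{sec:exact}

Replacing $\varphi$ by $\log g$, we assume from now on that $\varphi=\log g$. Let
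$\alpha\in(0,1]$ be a H\"older exponent for $\varphi$. Choose $b$ with
$\varphi\in\BB(b-1)$, take $K$ from Proposition \ref{prop:doubling}, and fix $m$ so
large that all the results of Section \ref{sec:approx} apply. Constants may now
depend on these choices. They do not depend on the integer $n$ below, and they depend
on the integer $\ell$ only when this is indicated.

We magnify $M$ so that the potential varies slowly. Let
\[\Gamma_n=L^n\Gamma L^{-n},\qquad M_n=\Gamma_n\backslash N,\qquad
  \varphi_n=\varphi\circ L^{-n}.\]
The automorphism $L^n$ induces a diffeomorphism $M\to M_n$ that commutes with $L$ and
carries $\varphi$ to $\varphi_n$. It is therefore enough to realize $\varphi_n$ on $M_n$
for one value of $n$. We have
\begin{equation}\label{eqn:slow}
  |\varphi_n(x)-\varphi_n(y)|\leq\eps\,d(x,y)^\alpha,\qquad
  \text{where }\eps=\eps_n=C\theta^{\alpha n}.
\end{equation}
The norms $\|\cdot\|_\beta$ and $\|\cdot\|_{1+\beta}$ are the H\"older norms on $N$ in the
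left-invariant frame, with difference quotients taken over distances at most $1$. We
write $\dv_\rho v=\rho^{-1}\dv(\rho v)$.

\subsection{A Divergence Equation}

As in Dacorogna and Moser \cite{DM90}, we correct the Jacobian by solving a divergence
equation. The diameter of $M_n$ is unbounded, so this equation cannot be solved with
bounds independent of $n$. We solve it up to a slowly varying remainder.

\begin{lemma}\label{lem:div}
Let $0<\beta<1$ and $n\geq\ell\geq0$. Let $\rho$ be the density obtained from a
$\Gamma_n$-invariant $K$-regular measure. To each $r\in C^\beta(M_n)$ one can assign a
function $\eta$ and a vector field $v$ on $M_n$ such that $\dv_\rho v-\eta=r$ and
\[\|\eta\|_\infty\leq\|r\|_\infty,\qquad
  \Lip(\eta)\leq C\theta^\ell\|r\|_\infty,\qquad
  \|v\|_{1+\beta}\leq C_{\ell,\beta}\|r\|_\beta .\]
The assignment does not depend on $\beta$, and $(\rho,r)\mapsto(\eta,v)$ is continuous
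from $C^\infty\times C^\beta$ to $C^0\times C^1$.
\end{lemma}

\begin{proof}
We first recall a local fact. Let $\Omega\subset N$ be an open parallelepiped and
$Y\subset\Omega$ a compact set. There is a linear operator that sends each
$\xi\in C^\beta$ with support in $Y$ and zero integral to a field $W$, supported in a
fixed compact subset of $\Omega$, with $\dv W=\xi$ and
$\|W\|_{1+\beta}\leq C(\Omega,Y,\beta)\|\xi\|_\beta$. To see this, let $u$ be the
Newtonian potential of $\xi$, and let $\zeta\in C_c^\infty(\Omega)$ equal $1$ near $Y$.
The field $\zeta\nabla u$ satisfies the required bound by the Schauder estimates, and
its divergence is $\xi+\nabla\zeta\cdot\nabla u$. The second term is smooth, has zero
integral, and has each derivative bounded by a multiple of $\|\xi\|_\infty$. It is
removed by the compactly supported Poincar\'e lemma, integrating in one variable at a
time.

Cover $M$ by the projections of finitely many open cubes $\Omega_a\subset N$ on which
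the projection is injective. Lift a subordinate partition of unity to functions
$\chi_a\in C_c^\infty(\Omega_a)$. For $i=(a,\gamma)$ with $\gamma\in\Gamma_\ell$, put
$\chi_i=\chi_a\circ L^{-\ell}\circ\gamma^{-1}$. These functions form a partition of unity
on $N$ of bounded multiplicity, and $\sum_i|\nabla\chi_i|\leq C\theta^\ell$. Define
\[r_i=\frac{\int\chi_i\,r\rho\,dx}{\int\chi_i\,\rho\,dx},\qquad
  \eta=-\sum_ir_i\chi_i .\]
The bounds on $\eta$ follow from $|r_i|\leq\|r\|_\infty$.

Each function $\rho\chi_i(r-r_i)$ has zero integral. Move it to $L^\ell\Omega_a$ by the
isometry $\gamma^{-1}$, apply the local fact, and move the result back. We obtain a field
$W_i$ with $\dv W_i=\rho\chi_i(r-r_i)$. Then $v=\rho^{-1}\sum_iW_i$ satisfies
$\dv_\rho v=r+\eta$. For given $\ell$ there are only finitely many local operators, and
the derivatives of $\log\rho$ are bounded by Lemma \ref{lem:gauss}. This gives the bound
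on $v$. Since $\Gamma_n\subset\Gamma_\ell$, both $\eta$ and $v$ are $\Gamma_n$-invariant.
Continuity follows from the formulas.
\end{proof}

\subsection{The Fixed Point Problem}\label{sec:fixed}

The exponent $\beta\in(0,1)$ will be chosen after Lemma \ref{lem:conj}, independently of
$n$. Let $\KK_n$ be the set of pairs $(\eta,v)$, consisting of a function and a vector
field on $M_n$, such that
\[\|\eta\|_\infty\leq\sqrt\eps,\qquad\Lip(\eta)\leq\eps,\qquad
  \|v\|_{1+\beta}\leq\sqrt\eps .\]
This is a compact convex subset of $C^0\times C^1$. For large $n$, we associate an
expanding map to each pair in $\KK_n$.

First put $\psi=\varphi_n+\eta$. Separating the terms with $i\leq n$ from the others, we
find
\[\sum_{i\geq1}|\eta(L^{n-i}x)-\eta(L^{n-i}y)|\leq2n\sqrt\eps+C\eps\,d_0(x,y)
  \leq1+d_0(x,y).\]
So the potential $\psi\circ L^n=\varphi+\eta\circ L^n$ on $M$ belongs to $\BB(b)$. By
Proposition \ref{prop:doubling}, the $\Gamma_n$-invariant measure
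\[\mu_\eta=L^n_*\mu_{\psi\circ L^n}\]
is $K$-regular. By \eqref{eqn:conf} and \eqref{eqn:slow}, it satisfies the hypotheses of
Proposition \ref{prop:jac} with $P=P(\psi\circ L^n)$. Let $\rho$, $\omega$, $F$ and
$\hat\psi$ be the objects that Section \ref{sec:approx} attaches to $\mu_\eta$.

Next, regard $v(x)$ as an element of $N$ and put
\[G(x)=x\,v(x),\qquad f=F\circ G .\]
The map $G$ commutes with $\Gamma_n$ and is within $C\sqrt\eps$ of the identity in $C^1$.
It induces a local diffeomorphism of $M_n$, so it is a diffeomorphism of $N$. Thus $f$ is
a $C^{1+\beta}$ diffeomorphism of $N$ with $f\circ\gamma=(L\gamma L^{-1})\circ f$ for
$\gamma\in\Gamma_n$. For large $n$ it expands $\|\cdot\|_A$ by at least $\sqrt\sigma$, and
it satisfies bounds of the form \eqref{eqn:Fbounds}. In particular, $f$ induces an
expanding map of $M_n$.

\begin{lemma}\label{lem:conj}
There is a bi-H\"older homeomorphism $h$ of $M_n$, homotopic to the identity, with
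$h\circ f=L\circ h$. It depends continuously on $f$ in the uniform topology. Its lift
satisfies
\[d(hx,x)\leq C,\qquad d(hx,hy)\leq C\,d(x,y)^\tau\quad\text{when }d(x,y)\leq1,\]
where $C$ and $\tau\in(0,1)$ do not depend on $n$, $\beta$ or $(\eta,v)$.
\end{lemma}

\begin{proof}
This is Shub's construction \cite{S69}. As $d(fx,Lx)\leq C$, the maps $L^{-j}f^j$ converge
uniformly and geometrically to a map $h$ within distance $C$ of the identity. This map
commutes with $\Gamma_n$, satisfies $hf=Lh$, and depends continuously on $f$. From
$h=L^{-j}hf^j$ we get
\[d(hx,hy)\leq C\theta^j\big(1+\Lip(f)^j\,d(x,y)\big)\qquad\text{for all }j\geq0.\]
Taking the largest $j$ with $\Lip(f)^jd(x,y)\leq1$ gives the H\"older bound.

Since $f$ is expanding, the same argument gives a H\"older map $h'=\lim f^{-j}L^j$. The maps
$hh'$ and $h'h$ lie at bounded distance from the identity and commute with $L$ and $f$
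respectively. By expansion, both are the identity.
\end{proof}

We now set $\beta=\alpha\tau$. The value $\log J_\omega G(x)$ is a smooth function of
$(x,v(x),Dv(x))$ that vanishes when $v(x)$ and $Dv(x)$ do. Its derivatives are bounded by
Lemma \ref{lem:gauss}(1), and its linear part in $v$ is $\dv_\rho v$. Taylor's formula gives
\begin{equation}\label{eqn:JG}
  \log J_\omega G=\dv_\rho v+\mathcal Q,\qquad
  \|\mathcal Q\|_\beta\leq C\|v\|_{1+\beta}^2\leq C\eps .
\end{equation}
Define a function on $M_n$ by
\[r(\eta,v)=\hat\psi\circ f-\varphi_n\circ h-\eta-\mathcal Q .\]
By \eqref{eqn:JF}, \eqref{eqn:JG} and the chain rule,
\begin{equation}\label{eqn:Jf}
  \log J_\omega f=P-\varphi_n\circ h+\big(\dv_\rho v-\eta-r(\eta,v)\big).
\end{equation}

\begin{lemma}\label{lem:error}
There is $C_1$ such that $\|r(\eta,v)\|_\beta\leq C_1\eps$ for all large $n$ and all
$(\eta,v)\in\KK_n$.
\end{lemma}

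\begin{proof}
The points $L^{-1}fx$ and $hx$ lie within distance $C$ of $x$. By Proposition
\ref{prop:jac} and \eqref{eqn:slow}, both $\hat\psi(fx)$ and $\varphi_n(hx)+\eta(x)$ are
within $C\eps$ of $\psi(x)$. With \eqref{eqn:JG}, this bounds $\|r\|_\infty$.

The functions $\hat\psi\circ f$ and $\eta$ have Lipschitz constants at most $C\eps$. When
$d(x,y)\leq1$, Lemma \ref{lem:conj} and \eqref{eqn:slow} give
$|\varphi_n(hx)-\varphi_n(hy)|\leq C\eps\,d(x,y)^{\alpha\tau}$. With \eqref{eqn:JG}, this
bounds the H\"older seminorm.
\end{proof}

\begin{proposition}\label{prop:fixed}
For every sufficiently large $n$, there is a pair $(\eta,v)\in\KK_n$ for which
$\log J_\omega f=P-\varphi_n\circ h$.
\end{proposition}

\begin{proof}
Given $(\eta,v)\in\KK_n$, let $\mathcal S(\eta,v)=(\eta',v')$ be the solution of
\[\dv_\rho v'-\eta'=r(\eta,v)\]
provided by Lemma \ref{lem:div}, where $\rho$ is the density attached to $\mu_\eta$. By
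Lemma \ref{lem:error},
\[\|\eta'\|_\infty\leq C_1\eps,\qquad\Lip(\eta')\leq CC_1\theta^\ell\eps,\qquad
  \|v'\|_{1+\beta}\leq C_{\ell,\beta}C_1\eps .\]
First fix $\ell$ with $CC_1\theta^\ell\leq1$. Then, for all large $n$, the other two bounds
are at most $\sqrt\eps$. So $\mathcal S$ maps $\KK_n$ into itself.

We check that $\mathcal S$ is continuous for fixed $n$. Consider a sequence in $\KK_n$ that
converges in $C^0\times C^1$. The measures $\mu_\eta$ converge vaguely, by the remark after
Theorem \ref{thm:rpf}. By ($*$) and \eqref{eqn:psihat}, the objects $\rho$, $F$ and
$\hat\psi$ converge in $C^\infty_{\mathrm{loc}}$. So $f$ converges in $C^1$, and $h$,
$\mathcal Q$ and $r$ converge uniformly. As the functions $r$ are bounded in $C^\beta$, they
converge in $C^{\beta/2}$. Lemma \ref{lem:div}, applied with the exponent $\beta/2$, shows
that $(\eta',v')$ converges in $C^0\times C^1$ to the image of the limit.

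By Schauder's fixed point theorem, $\mathcal S$ has a fixed point. At this point, the last
term of \eqref{eqn:Jf} vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Take $f$, $h$ and $\omega$ from Proposition \ref{prop:fixed}, and transport them from $M_n$
to $M$. Then $J_\omega f=e^P/(g\circ h)$, and \eqref{eqn:g} gives
\[\sum_{y\in f^{-1}x}\frac1{J_\omega f(y)}=e^{-P}\qquad\text{for all }x\in M .\]
This says that $f_*\omega=e^{-P}\omega$. Comparing total masses, we find $P=0$. Hence $f$
preserves the smooth positive density $\omega$.

By Moser's theorem \cite{M65}, two smooth positive densities of equal mass on a closed
connected manifold differ by a diffeomorphism isotopic to the identity. After conjugating
by such a diffeomorphism, we may assume that $\omega$ is a multiple of $\vol$. This proves
(1).

By (1), the probability $h_*\vol$ is fixed by $\LL_{\log g}^*$. Since
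$\LL_{\log g}1=1$, Theorem \ref{thm:rpf} gives (2).

For (3), undo the last conjugation along the isotopy. Next replace $v$ by $sv$ and let $s$
decrease to $0$. Finally, follow the maps $F_s$ of Proposition \ref{prop:expand} from
$F_1=F$ to $F_0=L$. Every map along this path is expanding.
\end{proof}

\subsection{Non-uniqueness}

The construction leaves room for a volume-preserving perturbation whose size does not
shrink with $n$. We use it to change the derivative at a fixed point.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Take any sequence $(\eta_n,v_n)\in\KK_n$, and put $\psi_n=\varphi+\eta_n\circ L^n$. By
\eqref{eqn:conf}, the measure $\mu_{\eta_n}$ is a constant multiple of
\[\exp\Big(\sum_{i=1}^n\big(\psi_n(L^{-i}y)-\psi_n(0)\big)\Big)\,d\mu_{\psi_n}(y).\]
Since $n\|\psi_n-\varphi\|_\infty\leq n\sqrt{\eps_n}\to0$, these measures converge vaguely to
\[\exp\Big(\sum_{i=1}^\infty\big(\varphi(L^{-i}y)-\varphi(0)\big)\Big)\,d\mu_\varphi(y).\]
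Normalize all the densities $\rho$ by $\rho(0)=1$, which affects neither $J_\omega$ nor
$\dv_\rho$. By ($*$), the corresponding $\rho$ and $F$ converge in
$C^\infty_{\mathrm{loc}}(N)$ to limits $\rho_\infty$ and $F_\infty$ that do not depend on the
sequence. The map $F_\infty$ is an expanding diffeomorphism of $N$. Let $p$ be its unique
fixed point, and let $B=DF_\infty(p)$, computed in the linear coordinates of $N$.

Choose a traceless matrix $S$ for which $s\mapsto\tr(Be^{sS})$ is not constant near $0$. If
$B$ is not scalar, take $S$ with $\tr(BS)\neq0$. If $B$ is scalar, take
$S=\operatorname{diag}(1,-1,0,\dots,0)$. Since $\dim N\geq2$, there is a smooth, compactly
supported, divergence-free field $W$ equal to $\rho_\infty(p)S(z-p)$ near $p$. To obtain it,
cut off a primitive of the closed form dual to this affine field.

The injectivity radius of $M_n$ tends to infinity, so for large $n$ the $\Gamma_n$-translates
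of $W$ have disjoint supports. Let $W_n$ be their sum, and let $\Xi_s$ be the time-$s$ flow of
$W_n/\rho$. This flow preserves $\omega$, commutes with $\Gamma_n$, and depends continuously on
$\eta$. It is within $C|s|$ of the identity in $C^1$, uniformly in $n$ and $\eta$.

Hence there is $s_0>0$, independent of $n$, such that for $|s|\leq s_0$ the map $F\circ\Xi_s$
is uniformly expanding and satisfies \eqref{eqn:Fbounds}. It also satisfies \eqref{eqn:JF}
with the same $\hat\psi$. Together with equivariance and continuity, these are the only
properties of $F$ used in Section \ref{sec:fixed}. So the proof of Theorem \ref{thm:A} applies
with $F\circ\Xi_s$ in place of $F$, the path in (3) now passing from $F\circ\Xi_s$ to $F$. For
each $|s|\leq s_0$ and each large $n$, we obtain a map $f_{n,s}=F\circ\Xi_s\circ G$ that is
smoothly conjugate to a realization of $\varphi$.

As $n\to\infty$, the lifts $f_{n,s}$ converge in $C^1_{\mathrm{loc}}$ to the composition of
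$F_\infty$ with the time-$s$ flow of $W/\rho_\infty$. This limit is expanding, fixes $p$, and
has derivative $Be^{sS}$ there. The fixed points $p_n=h^{-1}(0)$ of $f_{n,s}$ stay bounded by
Lemma \ref{lem:conj}, so they converge to $p$. Therefore
\[\tr Df_{n,s}(p_n)\longrightarrow\tr(Be^{sS}).\]
Let $\mathcal T$ be the set of traces of derivatives at fixed points of realizations of
$\varphi$. We have shown that the closure of $\mathcal T$ contains an interval, so $\mathcal T$
is infinite. An expanding map has finitely many fixed points, so each $C^1$ conjugacy class
contributes finitely many elements to $\mathcal T$. There are thus infinitely many classes.
\end{proof}

\subsection{Measures and Pressure Functions}

\begin{proof}[Proof of Corollary \ref{cor:C}]
Conjugacies between expanding maps are bi-H\"older, and they preserve pressure and equilibrium
states. By Theorem \ref{thm:gromov}, we may therefore assume that $f_0=L$. The geometric
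potential of each $f$ is H\"older and has zero pressure. This gives one inclusion in (1) and in
(2), and Theorem \ref{thm:A} gives the other.

For (3), approximate $\varphi$ uniformly by a H\"older potential, and let $(f,h)$ realize that
potential. Approximate $f$ in $C^1$ by a $C^\infty$ map $f'$. Then $f'$ is expanding, and by
structural stability \cite{S69} there is a conjugacy $h'$ from $f'$ to $f$ that is uniformly
close to the identity. Hence $\log|\det Df'|$ is uniformly close to $\log|\det Df|\circ h'$. If
both approximations are close enough, the pair $(f',h\circ h')$ has the required property.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A08} M.~Asaoka, \emph{On invariant volumes of codimension-one Anosov flows},
Invent. Math. \textbf{174} (2008), 435--462; erratum, \textbf{178} (2009), 449.

\bibitem{C93} E.~Cawley, \emph{The Teichm\"uller space of an Anosov diffeomorphism of $T^2$},
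Invent. Math. \textbf{112} (1993), 351--376.

\bibitem{CJQ99} G.~Cui, Y.~Jiang and A.~Quas, \emph{Scaling functions, Gibbs measures, and
Teichm\"uller spaces of circle endomorphisms}, Discrete Contin. Dyn. Syst. \textbf{5} (1999),
535--552.

\bibitem{DM90} B.~Dacorogna and J.~Moser, \emph{On a partial differential equation involving the
Jacobian determinant}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{7} (1990), 1--26.

\bibitem{D12} K.~Dekimpe, \emph{What an infra-nilmanifold endomorphism really should be\dots},
Topol. Methods Nonlinear Anal. \textbf{40} (2012), 111--136.

\bibitem{DG99} M.~Denker and M.~Gordin, \emph{Gibbs measures for fibred systems},
Adv. Math. \textbf{148} (1999), 161--192.

\bibitem{F70} J.~Franks, \emph{Anosov diffeomorphisms}, in Global Analysis, Proc. Sympos. Pure
Math. \textbf{14}, Amer. Math. Soc., 1970, 61--93.

\bibitem{GRH23} A.~Gogolev and F.~Rodriguez Hertz, \emph{Smooth rigidity for very non-algebraic
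expanding maps}, J. Eur. Math. Soc. \textbf{25} (2023), 3289--3323.

\bibitem{G81} M.~Gromov, \emph{Groups of polynomial growth and expanding maps},
Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{53} (1981), 53--73.

\bibitem{HJJ17} H.~Hu, M.~Jiang and Y.~Jiang, \emph{Infimum of the metric entropy of volume
preserving Anosov systems}, Discrete Contin. Dyn. Syst. \textbf{37} (2017), 4767--4783.

\bibitem{J08} Y.~Jiang, \emph{Teichm\"uller structures and dual geometric Gibbs type measure
theory for continuous potentials}, arXiv:0804.3104.

\bibitem{KM12} Y.-H.~Kim and E.~Milman, \emph{A generalization of Caffarelli's contraction theorem
via (reverse) heat flow}, Math. Ann. \textbf{354} (2012), 827--862.

\bibitem{KQ24} T.~Kucherenko and A.~Quas, \emph{Realization of Anosov diffeomorphisms on the
torus}, arXiv:2407.03184.

\bibitem{MS23} D.~Mikulincer and Y.~Shenfeld, \emph{On the Lipschitz properties of transportation
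along heat flows}, in Geometric Aspects of Functional Analysis, Lecture Notes in Math.
\textbf{2327}, Springer, 2023, 269--290.

\bibitem{M65} J.~Moser, \emph{On the volume elements on a manifold},
Trans. Amer. Math. Soc. \textbf{120} (1965), 286--294.

\bibitem{PR06} A.~A.~Pinto and D.~A.~Rand, \emph{Geometric measures for hyperbolic sets on
surfaces}, arXiv:math/0605402.

\bibitem{R72} M.~S.~Raghunathan, \emph{Discrete Subgroups of Lie Groups}, Springer, 1972.

\bibitem{S69} M.~Shub, \emph{Endomorphisms of compact differentiable manifolds},
Amer. J. Math. \textbf{91} (1969), 175--199.

\bibitem{W78} P.~Walters, \emph{Invariant measures and equilibrium states for some mappings which
expand distances}, Trans. Amer. Math. Soc. \textbf{236} (1978), 121--153.

\end{thebibliography}

\end{document}
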